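\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Vol}{\mathrm{Vol}}
\numberwithin{equation}{section}

\begin{document}
\title[Generic weighted projective spaces]{Einstein metrics on generic weighted projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
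Collapsing theory and a residue formula are used to prove that, outside a set of weights of density zero, the weighted projective space $\CP^2_{(r,q,p)}$ with $r\le q\le p$ admits an orbifold Einstein metric if and only if $p<q+r$. Nothing is assumed about the symmetry of the metric or the sign of the Einstein constant.
\end{abstract}
\maketitle

\section{Introduction}

The question studied here is which of the following four-dimensional orbifolds carry an Einstein metric.

\begin{definition}
Let $1\le r\le q\le p$ be pairwise coprime integers. The \emph{weighted projective space} $\CP^2_{(r,q,p)}$ is the quotient of the unit sphere of $\CC^3$ by the circle acting on the three coordinates with weights $r,q,p$.
\end{definition}

Only the three coordinate points can be singular, and their orbifold groups are cyclic of orders $r$, $q$ and $p$. All metrics are understood to be smooth in orbifold charts.

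\subsection{Einstein metrics}
The known results are conveniently stated in terms of
\begin{align}
\kappa=\frac{p-q-r}{2\sqrt{qr}}.
\end{align}
\begin{itemize}
\item If $\kappa<0$, that is $p<q+r$, there is an Einstein metric. It is obtained from Bryant's Bochner-K\"ahler metric \cite{Bryant,DG} by the conformal change of Derdzi\'nski \cite{Derdzinski}; see \cite[Section 1.1]{Viaclovsky}.
\item If $\kappa\ge1$, that is $p\ge(\sqrt q+\sqrt r)^2$, there is none. Viaclovsky proved this using an orbifold Hitchin-Thorpe inequality \cite[Theorem 1.2]{Viaclovsky}.
\item If $0\le\kappa<1$, the Hitchin-Thorpe inequality holds strictly. Existence in this range was posed as a problem in \cite{Viaclovsky}.
\end{itemize}
In the triangle of ratios $(r/p,q/p)$, these cases occupy one half, one sixth and one third of the area, respectively. The main result settles the last case for almost all weights.

\begin{theorem}\label{density}
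For almost every triple of weights, $\CP^2_{(r,q,p)}$ admits an Einstein metric if and only if $p<q+r$. That is, among the pairwise coprime triples with $r\le q\le p\le L$, the proportion for which this equivalence fails tends to zero as $L\to\infty$.
\end{theorem}

The weights that are covered can be described arithmetically.

\begin{definition}
A triple of weights is \emph{$N$-generic} if, for every ordering $(w,w',w'')$ of the triple and all integers $a,b,c$, not all zero, with $|a|,|b|,|c|\le N$, the weight $w$ does not divide $a(w')^2+bw'w''+c(w'')^2$.
\end{definition}

\begin{theorem}\label{main}
For every $\delta>0$ there is an $N$ with the following property. If $(r,q,p)$ is $N$-generic, and
\begin{align}\label{range}
r\ge\delta p,\qquad \delta\le\kappa\le1-\delta,
\end{align}
then $\CP^2_{(r,q,p)}$ admits no Einstein metric.
\end{theorem}

The following is an explicit family, along which $\kappa\to1/2$.

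\begin{corollary}\label{example}
For all sufficiently large $t$ prime to $3$, the weighted projective space with weights $(t^3,\,t^3+1,\,3t^3+t+3)$ admits no Einstein metric.
\end{corollary}

\begin{remark}
The constant $N$ comes from a compactness argument and is not effective. The remaining weights are not decided here. In particular, nothing is proved about $\CP^2_{(1,1,2)}$ or $\CP^2_{(1,1,3)}$.
\end{remark}

\subsection{Torus symmetry}
The closest recent work concerns Einstein metrics invariant under a two-torus. Li-Sun \cite{LiSun} and Broder-Lafuente \cite{BL} proved that such a metric on a closed simply connected four-manifold forces $\chi\ge3|\tau|$, and Li-Sun also restrict the self-intersection numbers of the invariant spheres \cite[Section 7]{LiSun}. Chen-Dong \cite{ChenDong} showed that a complete torus-invariant Ricci-flat metric on $\RR^4$ is flat or Taub-NUT. An obstruction of the same nature for invariant metrics appears in Section \ref{torus}. The point of Theorem \ref{main} is that it applies to \emph{all} metrics.

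The symmetry is supplied by the singularities. For generic weights the orbifold groups are nearly dense in a two-torus, so a sequence of Einstein metrics has torus-invariant limits at the scale of the curvature. These limits need not be compact. Each one is shown either to contradict the invariant obstruction, or to be a half-flat bubble containing a single singular point. Three such bubbles would use up all of the curvature energy, and this forces $\kappa\to1$.

The main tools are the $\epsilon$-regularity theorem of Cheeger-Tian \cite{CT} and the theory of collapse with bounded curvature \cite{Fukaya88,CFG}, in the form used by Naber-Tian \cite{NT} and Lott \cite{Lott07,Lott20}. The residue formula is a version with boundary of the localization formula of Bott and Berline-Vergne \cite{Bott,BV}, applied to a convex function in place of a polynomial. The anti-self-dual part of the derivative of a Killing field, on which it is evaluated, plays a related role in the work of Fine-Panov \cite{FP}. Controlling boundary terms by means of short Killing fields is an idea found in \cite{CT} and \cite{ChenDong}.

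\section{Curvature integrals}\label{torus}

Write $\mathfrak{so}(4)=\mathfrak{so}(3)_+\oplus\mathfrak{so}(3)_-$, with norms chosen so that the rotation of $\CC^2$ with speeds $(a,b)$ has components of length $|a\pm b|$. Let $F^\pm$ be the corresponding parts of the curvature, which are the curvatures of $\Lambda^2_\pm$. For an Einstein metric, the $2$-form $F^+$ is self-dual, $F^-$ is anti-self-dual, and $|F^\pm|^2=2|W^\pm|^2+R^2/24$. Put
\begin{align*}
\cE^\pm(M)=\frac1{4\pi^2}\int_M|F^\pm|^2\,dV.
\end{align*}
By the Gauss-Bonnet and signature formulas in \cite[Section 2]{Viaclovsky}, an Einstein metric on $M=\CP^2_{(r,q,p)}$ satisfies
\begin{align}
\cE^-(M)&=\frac2r+\frac2q+\frac2p-\frac r{pq}-\frac q{pr}-\frac p{qr}=\frac{4(1-\kappa^2)}{p},\label{eminus}\\
\cE^+(M)+\cE^-(M)&=\frac4r+\frac4q+\frac4p.\label{etotal}
\end{align}

\subsection{Commuting Killing fields}\label{commuting}
Consider an oriented four-dimensional metric with $\mathrm{Ric}=\lambda g$, and a two-dimensional abelian algebra $\ft$ of Killing fields which has a common zero. The discussion is local, and will be applied to the charts of a collapsed limit.

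The local orbit space $\Sigma$ is a surface with corners. The corners are the common zeros of $\ft$. Along each edge a line in $\ft$ vanishes; it acts by rotations about a totally geodesic surface, called an \emph{axis}. Fix an area form $\det$ on $\ft$, and set
\begin{align}\label{rho}
\varrho=\frac{|K\wedge K'|}{|\det(K,K')|},\qquad d\mu=4\pi^2\varrho\,dA,
\end{align}
where $K,K'$ is any basis of $\ft$ and $dA$ is the area element of $\Sigma$.

The twists $*(K\wedge K'\wedge dK)$ are constant for an Einstein metric, so they vanish here. Consequently the planes orthogonal to the orbits are tangent to totally geodesic surfaces, and the metric is locally $g_\Sigma+G_{\alpha\beta}\,d\theta^\alpha d\theta^\beta$, where $G$ is the Gram matrix of $\ft$. The edges are geodesics, the Gauss curvature of $\Sigma$ is a sectional curvature of $g$, and
\begin{align}\label{laplace}
\Delta_\Sigma\varrho=-2\lambda\varrho.
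\end{align}
These facts are standard; see \cite[Section 2]{Lott20} or \cite[Section 2]{BL}.

For $K\in\ft$, let $\Phi_K$ be the $\mathfrak{so}(3)_-$ component of $\nabla K$, and write $F=F^-$. The equation $\nabla_Y(\nabla K)=\Rm(Y,K)$ and the relation $[K,K']=0$ give
\begin{align}\label{kostant}
\nabla\Phi_K=-\iota_KF,\qquad F(K,K')=[\Phi_K,\Phi_{K'}].
\end{align}
The same equation has the following consequence.
\begin{itemize}
\item[($*$)] Along a curve of length at most $Cs$ on which $|\Rm|\le Cs^{-2}$, the quantity $s^{-1}|K|+|\nabla K|$ varies by a bounded factor.
\end{itemize}

\subsection{A residue formula}
Let $\omega_1,\omega_2,\omega_3$ be positive real numbers. In this subsection $(j,k,l)$ is a cyclic permutation of $(1,2,3)$. A chain of consecutive edges is \emph{modeled on $\omega$} if the edges are labeled cyclically by $D_1,D_2,D_3$, and there are $v_1,v_2,v_3\in\ft$ such that
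\begin{align}\label{relation}
\omega_1v_1+\omega_2v_2+\omega_3v_3=0,
\end{align}
$v_j$ vanishes along $D_j$, and at a corner $P_l$ between $D_j$ and $D_k$ the fields $v_j,v_k$ are the unit speed rotations of the two factors of the oriented space $\CC^2$. The area form is then normalized by $\det(v_j,v_k)=\omega_l$.

Choose $K,K'\in\ft$ with $\det(K',K)=1$, put $x_j=\det(v_j,K)$ and $x_j'=\det(v_j,K')$, and assume that all $x_j$ are nonzero. Then $x_jK'-x_j'K=v_j$, and hence
\begin{align}\label{cross}
x_j'x_k-x_jx_k'=\omega_l.
\end{align}
By \eqref{kostant}, $\Phi_{v_j}$ is a parallel unit section along $D_j$ which commutes with $\Phi_K$. Thus $\Phi_K=\phi_K\Phi_{v_j}$ along $D_j$ for a function $\phi_K$, and likewise for $K'$. These functions satisfy
\begin{align}\label{phi}
x_j\phi_{K'}-x_j'\phi_K=1\quad\text{on }D_j.
\end{align}

Let $f$ be a smooth, even, convex function on $\RR$, and put $\psi(\Phi)=f(|\Phi|)$. This is a smooth convex function on $\mathfrak{so}(3)_-$. Denote its gradient and Hessian at $\Phi_K$ by $\psi'$ and $\psi''$, and define
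\begin{align*}
e_f=\sum_{a,b}\psi''_{ab}\langle F^a,F^b\rangle\ge0,\qquad
\beta=\langle\psi',\nabla\Phi_{K'}\rangle,\qquad
\Res_l(f)=\frac{\omega_l}{x_jx_k}\,f\Big(\frac{x_j+x_k}{\omega_l}\Big).
\end{align*}
For $f(t)=t^2$, one has $e_f=2|F|^2$. Since $\sum\omega_jx_j=0$,
\begin{align}\label{sumres}
\sum_{l=1}^3\Res_l(t^2)=\sum_{l=1}^3\Big(\frac2{\omega_l}-\frac{\omega_l}{\omega_j\omega_k}\Big).
\end{align}

\begin{lemma}\label{residue}
The form $\beta$ descends to $\Sigma$. Let $U\subset\Sigma$ be a compact disc bounded by a chain modeled on $\omega$, running from $y_a\in D_a$ to $y_c\in D_c$, together with an arc $\gamma$ from $y_c$ to $y_a$. Then
\begin{align}\label{stokes}
\frac1{8\pi^2}\int_Ue_f\,d\mu=\sum_{\text{corners}}\Res_l(f)+\frac{x_c'}{x_c}f(\phi_K(y_c))-\frac{x_a'}{x_a}f(\phi_K(y_a))+\int_\gamma\beta.
\end{align}
If $U$ is bounded by a closed chain, or by a closed chain and a loop $\gamma$, the same formula holds with the terms that are no longer defined omitted.
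\end{lemma}

\begin{proof}
Since $\psi'$ is proportional to $\Phi_K$, equation \eqref{kostant} gives $\beta(K)=\beta(K')=0$. The form $\beta$ is also invariant, so it descends. Anti-self-duality gives $\psi''(F\wedge F)=-e_f\,dV$. Contracting with $K$ and $K'$,
\begin{align*}
-e_f\,dV(K,K',\cdot,\cdot)=2\psi''([\Phi_K,\Phi_{K'}],F)-2\psi''(\nabla\Phi_K\wedge\nabla\Phi_{K'}).
\end{align*}
The invariance of $\psi$ implies $\psi''[\xi,\Phi_K]=[\xi,\psi']$ for all $\xi$. The first term on the right is therefore $-2\langle\psi',[F,\Phi_{K'}]\rangle$. On the other hand,
\begin{align*}
d\beta=\psi''(\nabla\Phi_K\wedge\nabla\Phi_{K'})+\langle\psi',[F,\Phi_{K'}]\rangle.
\end{align*}
It follows that $2\,d\beta=e_f\,dV(K,K',\cdot,\cdot)$.

Orient $\Sigma$ by $dV(K,K',\cdot,\cdot)$, so that $d\beta=\frac12e_f\varrho\,dA$. In polar coordinates at $P_l$, this orientation is $dr_j\wedge dr_k$, where $D_j=\{r_j=0\}$. So the boundary passes from $D_j$ to $D_k$. By \eqref{phi}, the restriction of $\beta$ to $D_j$ is
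\begin{align*}
f'(\phi_K)\,d\phi_{K'}=\frac{x_j'}{x_j}\,d\big(f(\phi_K)\big).
\end{align*}
At $P_l$ one has $K=(-x_kv_j+x_jv_k)/\omega_l$, so $|\Phi_K|=|x_j+x_k|/\omega_l$. By \eqref{cross}, $x_j'/x_j-x_k'/x_k=\omega_l/(x_jx_k)$. Stokes' theorem now gives \eqref{stokes}.
\end{proof}

\begin{lemma}\label{negative}
Suppose that $\omega_3>\omega_1+\omega_2$. There are a Lipschitz function $f$ as above and a nonempty open set of $K\in\ft$ for which $\sum_{l=1}^3\Res_l(f)<0$.
\end{lemma}

\begin{proof}
For $K=v_1$, one has $(x_1,x_2,x_3)=(0,-\omega_3,\omega_2)$. The numbers $|x_j+x_k|/\omega_l$ are then $(\omega_3-\omega_2)/\omega_1>1$ for $l=1$, and $1$ for $l=2,3$. Choose $c$ strictly between these two values, and let $f$ vanish on $[-c,c]$ and be positive elsewhere. For $K$ near $v_1$ with $x_1\ne0$, only $\Res_1(f)$ is nonzero. It is negative because $x_2x_3<0$.
\end{proof}

These two lemmas already exclude Einstein metrics on $\CP^2_{(r,q,p)}$ invariant under the standard torus action when $p>q+r$, since the orbit space is a triangle modeled on $(r,q,p)$.

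\section{Collapsed limits}\label{limits}

Assume from now on that Theorem \ref{main} is false for some $\delta$. Then there are Einstein metrics $g_i$ on weighted projective spaces $M_i$ whose weights are $i$-generic and satisfy \eqref{range}. The weights will be written $(w_1,w_2,w_3)=(r,q,p)$, with the index $i$ suppressed. The singular point of order $w_j$ is $P_j$, and $S=\{P_1,P_2,P_3\}$. Subsequences will be taken freely, and the positive constants $c,C$ do not depend on $i$.

Genericity implies that $w_j>i$. One may assume that $w_j/p\to\omega_j\in[\delta,1]$ and $p\,\cE^-(M_i)\to A$. By \eqref{range}, \eqref{eminus} and \eqref{sumres},
\begin{align}\label{A}
1=\omega_3>\omega_1+\omega_2,\qquad 0<A<4,\qquad A=\sum_{l=1}^3\Res_l(t^2).
\end{align}

\subsection{Curvature bounds}
The theorem of Cheeger-Tian \cite[Theorem 0.8]{CT} provides universal constants $\epsilon_0$ and $C$ with the following property. If $B(x,s)$ is a ball with compact closure in an Einstein four-manifold, $|\lambda|s^2\le3$, and $\int_{B(x,s)}|\Rm|^2\le\epsilon_0$, then $|\Rm|\le Cs^{-2}$ on $B(x,s/2)$. No volume bound is required. By \eqref{etotal}, $\int_{M_i}|\Rm|^2\to0$. Applying the theorem in $M_i\setminus S$ gives, for large $i$,
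\begin{align}\label{CT}
|\Rm|(x)\le C\big(|\lambda_i|+d(x,S)^{-2}\big).
\end{align}
The Bishop-Gromov inequality holds on orbifolds \cite{Borzellino}. In particular,
\begin{align}\label{bishop}
p\,\Vol(B(P_j,s))\le Cs^4\quad\text{whenever }|\lambda_i|s^2\le C.
\end{align}

Suppose that the $g_i$ have been rescaled so that, for some $j$ and some $C$,
\begin{align}\label{bounded}
\limsup_{i\to\infty}\ \sup_{B(P_j,s)}|\Rm|\le C\quad\text{for every }s.
\end{align}
Cover these balls by \emph{charts}, that is, by balls of fixed radius in tangent spaces, with the metrics pulled back by the exponential maps. Let $\cG_i$ be the pseudogroup of local isometries between charts which commute with the maps to $M_i$. The following holds along a subsequence; see \cite{Fukaya88}, \cite{CFG}, \cite[Section 5]{Lott07} and \cite[Section 3.1]{Lott20}.
\begin{enumerate}
\item[(a)] The charts converge smoothly to charts with $\mathrm{Ric}=\lambda g$. The $1$-jets of $\cG_i$ converge, in the Hausdorff sense on compact sets, to those of a closed pseudogroup $\cG$ of oriented local isometries. The orbit space $\Sigma$ of $\cG$ is the pointed Gromov-Hausdorff limit of $(M_i,P_j)$.
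\item[(b)] The elements of $\cG$ near the identity are generated by a locally constant sheaf $\fn$ of nilpotent Lie algebras of Killing fields. The orbits of $\cG$ are closed submanifolds tangent to $\fn$, the isotropy groups are compact, and the slice theorem holds.
\end{enumerate}
These results are local. They apply to orbifolds because the orthonormal frame bundle of an orbifold is a manifold; see also \cite{Ding}. The limit charts, together with $\cG$, will be denoted by $X$.

\subsection{Singular points}
For $\{j,k,l\}=\{1,2,3\}$, the orbifold group at $P_j$ acts on $(z_k,z_l)\in\CC^2$ with weights $(w_k,w_l)$. It lies in the torus $T=\RR^2/\ZZ^2$ of diagonal unitary matrices, and is equal to $\Lambda_{jk}/\ZZ^2$, where
\begin{align}\label{lattice}
\Lambda_{jk}=\ZZ\,(0,1)+\ZZ\,(1/w_j,\alpha_{jk}),\qquad \alpha_{jk}=\frac{\bar w_kw_l}{w_j}\pmod 1,
\end{align}
and $\bar w_k$ is an inverse of $w_k$ modulo $w_j$. The Chinese remainder theorem gives
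\begin{align}\label{crt}
\alpha_{jk}+\alpha_{kj}\equiv\frac{w_l}{w_jw_k}=O(1/p)\pmod1.
\end{align}

The next lemma is related to the restriction on collapsing singularities found by Ding \cite{Ding}.

\begin{lemma}\label{corner}
Let $y_i\to y$ be points of a chart which lie over singular points. Then the isotropy group of $y$ is $T$, and $\fn$ is its Lie algebra $\ft$. For some $\epsilon>0$ and all large $i$, every element of $\cG_i$ that moves $y_i$ by less than $\epsilon$ belongs to the orbifold group of $y_i$. Conversely, each common zero of $\ft$ is the limit of exactly one such sequence $y_i$.
\end{lemma}

\begin{proof}
Consider first any point $y$ at which all of $\fn$ vanishes. It is isolated in its orbit. Hence there is an $\epsilon>0$ such that the elements of $\cG_i$ moving $y$ by less than $2\epsilon$ move it by $o(1)$. These elements are closed under composition. They form a finite group $H_i$, and $H_i$ converges to the isotropy group of $y$. The group $H_i$ fixes the center of mass of $H_iy$, so it is the orbifold group of that point. If $\fn\ne0$, then $H_i$ is nontrivial, and the center of mass lies over a singular point. No other point over $S$ lies near $y$, since its orbifold group would be contained in $H_i$ and would have two nearby fixed points.

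Now let $y_i\to y$ lie over $P_j$. The orbifold groups converge to a closed subgroup of $T$. If this subgroup were proper, a nontrivial character $(a,b)$ would vanish on it. For large $i$ this character would map the orbifold group into a small neighborhood of the identity, and would therefore vanish on it too. Then $w_j$ would divide $aw_k^2+bw_kw_l$, contrary to genericity. So the limit is $T$, and $\ft\subset\fn$.

The adjoint action of $\ft$ on $\fn$ is both semisimple and nilpotent, so $\ft$ is central. Every field in $\fn$ thus vanishes at the isolated fixed point $y$ of $T$, and its derivative there commutes with a maximal torus of $\mathrm{SO}(4)$. Hence $\fn=\ft$. The remaining statements follow from the first paragraph.
\end{proof}

The proof uses the curvature bound only on one ball of fixed radius about the singular point. It shows that a smaller ball is the quotient of a ball in a chart by the orbifold group. Therefore,
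\begin{align}\label{lower}
|\Rm|\le1\text{ on }B(P_j,1)\quad\Longrightarrow\quad p\,\Vol(B(P_j,1))\ge c.
\end{align}

The discussion in Section \ref{commuting} now applies to $X$. By Lemma \ref{corner}, the principal isotropy group is trivial. The slice theorem then shows that $\Sigma$ is a two-dimensional orbifold whose local models are surfaces with corners. Here the \emph{boundary} means the set where a nonzero element of $\ft$ vanishes. The corners correspond bijectively to the singular points that stay at bounded distance from the base point, and their orbifold groups in $\Sigma$ are trivial. Since the boundary is nonempty, $\Sigma$ is a good orbifold. Thus $\Sigma=\tilde\Sigma/\Gamma$, where $\tilde\Sigma$ is a complete simply connected surface with corners. Over $\tilde\Sigma$, the sheaf $\ft$ is a fixed vector space.

The measures $p\,dV_{g_i}$ converge to a measure of the form \eqref{rho}, for an area form on $\ft$ which is parallel up to sign; compare \cite{Fukaya87} and \cite[Section 3.1]{Lott20}. Indeed, by \eqref{lower} and Bishop-Gromov, the counting measures of $\cG_i$ divided by $p$ have locally finite nonzero limits. Near the identity such a limit is translation invariant, so it is a Haar measure on $\ft$, and these Haar measures agree on overlapping charts. Integration over the orbits gives \eqref{rho}. Near a corner $P_l$, the limit is $\omega_l^{-1}$ times the volume measure of the chart. So the two unit speed rotations at $P_l$ span area $\omega_l$, as in Section \ref{torus}.

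Put $\cE^\pm(X)=(4\pi^2)^{-1}\int_\Sigma|F^\pm|^2d\mu$. Both numbers are finite by \eqref{etotal}, and
\begin{align}\label{fatou}
0\le\cE^-(X)\le A.
\end{align}

\subsection{Edges}
The two edges at a corner $P_j$ come from the $z_k$-axis and the $z_l$-axis. They will be said to have types $(j,k)$ and $(j,l)$ at that corner. Nothing so far says that the edges join the corners as the coordinate lines do. This is where the quadratic part of the genericity condition is used.

\begin{lemma}\label{edge}
Every component of $\partial\tilde\Sigma$ which contains a corner is a chain modeled on $(\omega_1,\omega_2,\omega_3)$.
\end{lemma}

\begin{proof}
Let an edge join two corners, with types $(j,k)$ and $(j',k')$ at its ends. Use the coordinates $(\xi,\eta)$ of \eqref{lattice} on $\ft$ at each end. Continuation of Killing fields along the edge is a linear map $B$ in these coordinates, and $B(0,1)=\pm(0,1)$. Complex conjugation of $\CC^2$ preserves the orientation and the orbifold group, so the sign may be taken to be $+$. A rotation of the axis turns in opposite senses at its two zeros. Hence
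\begin{align*}
B(\xi,\eta)=(-a\xi,\ \eta+b\xi),\qquad a>0.
\end{align*}

Lift the edge to a geodesic, and pull back the metric to a thin tube about it by the normal exponential map. Do the same in $M_i$, along geodesics from $P_j$ with converging initial vectors. The metrics on the tubes converge smoothly. The circle $\{\xi=0\}$ fixes the limit geodesic pointwise. So for some $\epsilon>0$, each $(\xi,\eta)$ with $|\xi|<\epsilon$ continues along a thinner tube as a local isometry, and agrees with $B(\xi,\eta)$ at the far end.

For large $i$, each $(\xi,\eta)\in\Lambda_{jk}$ with $|\xi|<\epsilon$ therefore continues along the tube as an element of $\cG_i$, uniformly close to the limit isometry. It moves the singular point at the far end by $o(1)$. By Lemma \ref{corner}, it belongs to the orbifold group of that point. Let $B_i(\xi,\eta)\in\Lambda_{j'k'}$ be its representative nearest to $B(\xi,\eta)$.

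Then $B_i-B\to0$ uniformly on these lattice points, and $B_i(0,1)=(0,1)$. Continuation respects composition, so $B_i$ is additive where it is defined. It therefore extends to a linear map, and $B_i\to B$. Reversing the edge shows that $B_i\Lambda_{jk}=\Lambda_{j'k'}$. Writing $B_i(\xi,\eta)=(-a_i\xi,\eta+b_i\xi)$ and using \eqref{lattice}, one finds
\begin{align}\label{match}
a_i=\frac{w_j}{w_{j'}},\qquad \alpha_{jk}+\alpha_{j'k'}\equiv-\frac{b_i}{w_j}=O(1/p)\pmod1.
\end{align}

Suppose that $\{j,k\}\ne\{j',k'\}$, and write these sets as $\{m,n\}$ and $\{m,n'\}$. By \eqref{crt} and \eqref{match}, $\alpha_{mn}\pm\alpha_{mn'}\equiv O(1/p)$. This means that $w_m$ divides $w_{n'}^2\pm w_n^2-uw_nw_{n'}$ for a bounded integer $u$. If instead $(j',k')=(j,k)$, then $w_j$ divides $2w_l-uw_k$ for a bounded integer $u$. Both conclusions contradict genericity.

Thus $(j',k')=(k,j)$. Comparing \eqref{match} with \eqref{crt} gives $b_i=-w_l/w_k$ for large $i$. In the limit,
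\begin{align*}
B(1,0)=-\frac{\omega_j}{\omega_k}(1,0)-\frac{\omega_l}{\omega_k}(0,1).
\end{align*}
Let $v_k,v_l$ be the rotations at $P_j$, and $v_j,v_l$ the rotations at $P_k$. The last equation is then \eqref{relation}. The lemma follows by applying this to the edges in succession.
\end{proof}

\section{Orbit spaces}\label{orbit}

Let $d$ denote the distance in $\Sigma$ from the base corner, and $B_s=\{d<s\}$. The goal of this section is the following.

\begin{proposition}\label{bubble}
Suppose that \eqref{bounded} holds at $P_j$ and that $X$ is not flat. Then $\lambda=0$, the space $\Sigma$ has exactly one corner, and
\begin{align*}
\cE^-(X)=0,\qquad \cE^+(X)\ge4/\omega_j,\qquad \mu(B_s)=o(s^4)\ \text{ as }s\to\infty.
\end{align*}
\end{proposition}

\subsection{Topology}

\begin{lemma}\label{shape}
One has $\lambda=0$. Moreover, either $\Sigma$ is a half-plane with one, two or three corners, or it is an annulus $S^1\times[0,\infty)$ with three corners. In both cases $\partial\Sigma$ is a chain modeled on $\omega$. In the second case the monodromy of $\ft$ is $\pm1$.
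\end{lemma}

\begin{proof}
Minimizing geodesics of $\tilde\Sigma$ lift to geodesics in the charts, and nearby curves project to curves that are no longer. So the second variation formula and the Laplacian comparison theorem apply to the distance function of $\tilde\Sigma$.

If $\lambda>0$, Myers' argument shows that $\tilde\Sigma$ is a compact disc. By Lemma \ref{edge}, its boundary is a closed chain with $3m$ corners, $m\ge1$. Lemma \ref{residue} gives $m\sum_l\Res_l(f)\ge0$, which contradicts Lemma \ref{negative}. Hence $\lambda\le0$.

Next suppose that $\mu(\Sigma)<\infty$. The following is Yau's Liouville argument \cite{Yau}; the function $\varrho$ is used similarly in \cite{NT,Lott20}. For any real $b$, let $u=\max(\log\varrho-b,0)$. This function vanishes near $\partial\Sigma$, and by \eqref{laplace} it is a weak subsolution of $\mathrm{div}(\varrho\nabla u)=0$. The curvature is bounded, so iterating ($*$) gives $u\le C(1+d)$. Let $\chi$ be a cutoff function equal to $1$ on $B_s$, vanishing outside $B_{2s}$, with $|\nabla\chi|\le1/s$. Integration by parts yields
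\begin{align*}
\int\chi^2|\nabla u|^2d\mu\le4\int u^2|\nabla\chi|^2d\mu\le C\mu(\Sigma\setminus B_s)\to0.
\end{align*}
So $u$ is constant, and hence zero, for every $b$. This is absurd, and therefore $\mu(\Sigma)=\infty$. Since $\cE^-(X)<\infty$, it follows that $\lambda=0$. Also, $\Sigma$ is noncompact.

The surface $\tilde\Sigma$ contains no line. Otherwise, as in the splitting theorem \cite{CG}, Laplacian comparison and the maximum principle would show that a Busemann function is smooth and harmonic in the charts, with gradient of length one. But a smooth invariant function has a critical point at a corner.

The components of $\partial\tilde\Sigma$ are noncompact, since $\tilde\Sigma$ is noncompact and simply connected. An arc joining two of them would cut $\tilde\Sigma$ into two noncompact pieces, and then there would be a line. So $\partial\tilde\Sigma$ is connected, and $\tilde\Sigma$ is a half-plane whose boundary is a chain modeled on $\omega$.

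The group $\Gamma$ preserves the labels, and acts freely and transitively on the corners with a given label. No element reverses the boundary, since it would fix a corner or exchange two adjacent corners. If there are at most three corners, then $\Gamma$ is trivial. Otherwise $\Gamma$ is infinite cyclic, generated by a shift through three corners, and $\Sigma$ is an annulus. The shift preserves the orientation of $X$ and the labels, so it takes the pair of rotations $(v_j,v_k)$ to $\pm(v_j,v_k)$.
\end{proof}

The form $\beta$ is unchanged when $K$ and $K'$ both change sign. Lemma \ref{residue} therefore applies in either case.

\subsection{Short Killing fields}
By \eqref{CT} and \eqref{bishop}, $|\Rm|\le Cd^{-2}$ for large $d$, and $\mu(B_s)\le Cs^4$. Also,
\begin{align*}
\epsilon(s):=\int_{\{d\ge s/2\}}|\Rm|^2d\mu\to0\quad\text{as }s\to\infty.
\end{align*}
By Bishop-Gromov, the set $\{s/2\le d\le3s\}$ is covered by a bounded number of balls of radius $s/10$ centered in it. Each has area at most $Cs^2$, since the Gauss curvature is at least $-Cs^{-2}$ and the edges are geodesics. Apply the coarea formula to a smoothing of $d$. It gives a regular level set in $\{s\le d\le2s\}$, with a component $\gamma_s$ separating $B_{s/2}$ from infinity, such that
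\begin{align}\label{coarea}
\mathrm{Length}(\gamma_s)\le Cs,\qquad \int_{\gamma_s}|\Rm|^2\varrho\le C\epsilon(s)/s.
\end{align}
In the half-plane case, $\gamma_s$ is an arc from a point $y_c$ on the outgoing unbounded edge $D_c$ to a point $y_a$ on the incoming unbounded edge $D_a$. In the annulus case it is a loop.

\begin{lemma}\label{short}
There are $K_s\in\ft$, bounded away from zero, such that
\begin{align*}
\int_{\gamma_s}|\nabla\Phi_{K_s}|\to0\quad\text{as }s\to\infty.
\end{align*}
In the half-plane case, $\Phi_{K_s}$ also tends to zero at $y_a$ and $y_c$.
\end{lemma}

\begin{proof}
\emph{The annulus.} A geodesic through a point of $\gamma_s$ stays away from $\partial\Sigma$ for time $s/4$ in both directions. Along it, the shape operator of the orbits is finite and solves the Riccati equation, with curvature term $O(s^{-2})$. It is therefore $O(1/s)$ at the given point. Thus $|\nabla\log\varrho|\le C/s$ and $|\nabla\log|K||\le C/s$ on $\gamma_s$, for all nonzero $K\in\ft$.

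Fix an inner product on $\ft$ with area form $\det$. Choose a unit vector $K_s$ whose Killing field satisfies $|K_s|^2\le\varrho$ at one point of $\gamma_s$. Then $|K_s|^2\le C\varrho$ on all of $\gamma_s$. By \eqref{kostant}, \eqref{coarea} and the Cauchy-Schwarz inequality,
\begin{align*}
\int_{\gamma_s}|\nabla\Phi_{K_s}|\le C\int_{\gamma_s}|\Rm|\,\varrho^{1/2}\le C\epsilon(s)^{1/2}.
\end{align*}

\emph{The half-plane.} Let $h$ be the length along $D_a$ of a field $K\in\ft$ with $\det(v_a,K)=1$; it does not depend on the choice of $K$. The axis has Gauss curvature $-h''/h=O(s^{-2})$, and $h$ is positive. The Riccati equation gives $|h'|\le Ch/s$ on the segment of $D_a$ within distance $s/4$ of $y_a$. So $h$ is comparable to $h_s=h(y_a)$ on this segment.

At a point $y$ of the segment, $\nabla K$ rotates the tangent plane of the axis with speed $\pm h'$. Adding multiples of $v_a$ to $K$ changes only the speed in the normal plane. There is thus a unique $K_y$ with $\det(v_a,K_y)=1$ and $\Phi_{K_y}(y)=0$, and it satisfies $|\nabla K_y|(y)\le Ch_s/s$. Put $K_s=K_{y_a}$. By ($*$),
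\begin{align}\label{Ks}
|K_s|\le Ch_s\quad\text{on }\gamma_s.
\end{align}

Consider the geodesic leaving the edge orthogonally at $y$, with arclength $n$. Along it $v_a$ and $K_y$ are Jacobi fields, so in a parallel frame
\begin{align*}
v_a=n\,e+O(n^3/s^2),\qquad K_y=h\,e'+O(h_sn/s),
\end{align*}
where $e,e'$ are orthonormal. Hence $\varrho\ge cnh_s$ for $0<n\le cs$. In particular, these geodesics do not return to $\partial\Sigma$ in that time. After decreasing $c$, they define nearly Euclidean Fermi coordinates.

A smaller Fermi rectangle, with sides still comparable to $s$, is embedded in $\Sigma$. Indeed, a shortest path from one of its points to $\partial\Sigma$ lifts to the larger rectangle, so it must be the normal segment. Integrating $\varrho$ over the smaller rectangle gives
\begin{align}\label{collar}
\mu(B(y_a,s))\ge cs^3h_s.
\end{align}
Since $\mu(B_{3s})\le Cs^4$, it follows that $h_s\le Cs$.

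Near $\gamma_s$ one has $\Delta|\Rm|\ge-Cs^{-2}|\Rm|$. Apply the mean value inequality for subsolutions under a lower Ricci bound \cite{SC} in $M_i$, and pass to the limit. Together with Bishop-Gromov and \eqref{collar}, this gives, for $y\in\gamma_s$,
\begin{align*}
|\Rm|^2(y)\le\frac{C}{\mu(B(y,s/10))}\int_{B(y,s/10)}|\Rm|^2d\mu\le\frac{C\epsilon(s)}{s^3h_s}.
\end{align*}
By \eqref{kostant} and \eqref{Ks},
\begin{align*}
\int_{\gamma_s}|\nabla\Phi_{K_s}|\le C\big(\epsilon(s)\,h_s/s\big)^{1/2}\to0.
\end{align*}
Since $\Phi_{K_s}(y_a)=0$, the last assertion follows as well.
\end{proof}

\subsection{Boundary terms}

\begin{proof}[Proof of Proposition \ref{bubble}]
Choose a sequence $s\to\infty$ along which the lines $\RR K_s$ converge. Take $K$ and $f$ as in Lemma \ref{negative}, with $K$ outside the limit line, and put $K'=K_s/\det(K_s,K)$. Then $K'$ converges in $\ft$ and still satisfies the conclusions of Lemma \ref{short}. Apply Lemma \ref{residue} to the compact regions cut off by $\gamma_s$; these exhaust $\Sigma$. Since $f$ is Lipschitz, $\int_{\gamma_s}\beta\to0$.

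\emph{Three corners.} In the annulus case there are no endpoint terms in \eqref{stokes}. In the half-plane case $a=c$, and by \eqref{phi} the sum of the endpoint terms is at most
\begin{align*}
C|x_a'|\,|\phi_K(y_c)-\phi_K(y_a)|=C|x_a|\,|\phi_{K'}(y_c)-\phi_{K'}(y_a)|\to0
\end{align*}
in absolute value. In both cases $\sum_l\Res_l(f)\ge0$, a contradiction.

\emph{One or two corners.} Now $a\ne c$; let $b$ be the third index. The fields $v_a$ and $v_c$ span $\ft$, and each vanishes with bounded derivative at one end of $\gamma_s$. By ($*$), $\Phi_K$ is bounded on $\gamma_s$. So $\int_{\gamma_s}\beta\to0$ also for the function $t^2$.

Denote the limits of $x_a',x_c'$ by the same letters. By \eqref{phi} these limits are nonzero, $\phi_K(y_a)\to-1/x_a'$, and $\phi_K(y_c)\to-1/x_c'$. The endpoint terms therefore converge to
\begin{align*}
I(f)=\frac{x_c'}{x_c}f(1/x_c')-\frac{x_a'}{x_a}f(1/x_a').
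\end{align*}
By \eqref{cross}, $x_a'x_c-x_ax_c'=\sigma\omega_b$, where $\sigma=1$ if there is one corner and $\sigma=-1$ if there are two. Multiplying $I(t^2)$ by $1=\sigma(x_a'x_c-x_ax_c')/\omega_b$ and expanding gives
\begin{align*}
I(t^2)=\sigma\big(\Theta-\Res_b(t^2)\big),\qquad\text{where}\quad \Theta=\frac{(x_a'+x_c')^2}{\omega_b\,x_a'x_c'}.
\end{align*}
If there is one corner, it is $P_b$. If there are two, $P_b$ is the missing one. Thus \eqref{stokes} and \eqref{A} yield
\begin{align}\label{theta}
\cE^-(X)=\Theta\quad\text{(one corner)},\qquad \cE^-(X)=A-\Theta\quad\text{(two corners)}.
\end{align}
In either case \eqref{fatou} gives $0\le\Theta\le A<4$. But from its definition, either $\Theta\le0$ or $\Theta\ge4/\omega_b\ge4$. Hence $\Theta=0$, that is, $x_c'=-x_a'$.

If there are two corners, then $x_a'(x_a+x_c)=-\omega_b$. Substituting gives $I(f)=\Res_b(f)$, so the end contributes exactly the residue of the missing corner. Again $\sum_l\Res_l(f)\ge0$, a contradiction.

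So there is one corner, $b=j$, and $\cE^-(X)=0$. The first formula of \eqref{theta} was derived using only the two rotations at this corner. It therefore also holds with the orientation reversed and $v_c$ replaced by $-v_c$. Consequently, $\cE^+(X)$ is either zero or at least $4/\omega_j$. It is not zero, since $X$ is not flat.

It remains to estimate the volume. Put the metric $g_\Sigma+G_{\alpha\beta}d\theta^\alpha d\theta^\beta$ on the product of $\Sigma$ with the torus $\ft/2\pi(\ZZ v_a+\ZZ v_c)$, and collapse the circles generated by $v_a$ and $v_c$ over the two edges. The result is locally isometric to $X$. It is a complete Ricci-flat manifold homeomorphic to $\RR^4$, with $\int|\Rm|^2<\infty$, whose volume measure projects to $\omega_j\mu$.

If $\mu(B_s)/s^4$ did not tend to zero, this manifold would have Euclidean volume growth, and would be ALE by Bando-Kasue-Nakajima \cite{BKN}. The group at infinity would be trivial, because $\RR^4$ is simply connected at infinity. The equality case of Bishop-Gromov would then make the metric flat, a contradiction.
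\end{proof}

\section{Non-existence of Einstein metrics}

\begin{proof}[Proof of Theorem \ref{main}]
Continue with the sequence of Section \ref{limits}. Let $\rho_j$ be the largest $s$ such that $|\Rm|\le s^{-2}$ on $B(P_j,s)$. Then
\begin{align}\label{scale}
\rho_j^2\sup_{B(P_j,\rho_j)}|\Rm|=1,\qquad |\lambda_i|\rho_j^2\le C.
\end{align}
For this proof only, renumber the singular points and their weights so that $\rho_1\le\rho_2\le\rho_3$. The following two statements will be proved by induction on $n$.
\begin{enumerate}
\item[(i)] For every $m<n$, $d(P_m,P_n)/\rho_n\to\infty$.
\item[(ii)] The metrics $\rho_n^{-2}g_i$ satisfy \eqref{bounded} at $P_n$, and Proposition \ref{bubble} applies to their limit $X_n$.
\end{enumerate}

Suppose that (i) fails for some $m<n$, so that $d(P_m,P_n)\le C\rho_n$ along a subsequence. If $\rho_n/\rho_m$ is bounded, then $P_n$ gives a second corner of $X_m$, contradicting Proposition \ref{bubble}. Otherwise, assume that $\rho_n/\rho_m\to\infty$. For any fixed $s$ and large $i$, Bishop-Gromov and \eqref{scale} give
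\begin{align*}
\frac{p\,\Vol(B(P_n,\rho_n))}{\rho_n^4}\le\frac{p\,\Vol(B(P_m,(C+1)\rho_n))}{\rho_n^4}\le C'\,\frac{p\,\Vol(B(P_m,s\rho_m))}{(s\rho_m)^4}.
\end{align*}
The right-hand side tends to $C'\mu(B_s)/s^4$, computed in $X_m$. By Proposition \ref{bubble}, this is arbitrarily small for large $s$. That contradicts \eqref{lower}, and (i) follows.

For (ii), let $x$ lie within a bounded multiple of $\rho_n$ from $P_n$. By (i), for large $i$ either $d(x,S)\ge\rho_n$, or $x\in B(P_m,\rho_n)$ for some $m\ge n$. In the first case \eqref{CT} and \eqref{scale} give $|\Rm|(x)\le C\rho_n^{-2}$. In the second case the same bound holds because $\rho_m\ge\rho_n$. This proves \eqref{bounded}. The limit is not flat by \eqref{scale}, so the induction is complete.

By (i), for each fixed $s$ the three balls $B(P_n,s\rho_n)$ are disjoint when $i$ is large. Proposition \ref{bubble} therefore gives
\begin{align*}
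\lim_{i\to\infty}p\,\cE^+(M_i)\ge\sum_{n=1}^3\cE^+(X_n)\ge\sum_{n=1}^3\frac4{\omega_n}.
\end{align*}
By \eqref{etotal}, the left-hand side equals $\sum_n4/\omega_n-A$. So $A\le0$, which contradicts \eqref{A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
By the results recalled in the introduction, the equivalence can fail only when $0\le\kappa<1$. Fix $\delta>0$, and let $N$ be given by Theorem \ref{main}. The number of triples with $p\le L$ and $0\le\kappa<1$ which violate \eqref{range} is at most $C\delta L^3+O(L^2)$, with $C$ independent of $\delta$.

Next count the triples that are not $N$-generic. There are finitely many quadratic forms $Q$ to consider. For each pair $w',w''\le L$ with $Q(w',w'')\ne0$, the integer $Q(w',w'')=O(L^2)$ has $O(L^{1/2})$ divisors. At most two coprime pairs of positive integers satisfy $Q(w',w'')=0$. So there are $O(L^{5/2})$ such triples, with a constant depending on $N$.

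The number of pairwise coprime triples with $p\le L$ is at least $cL^3$. The upper density of the exceptions is therefore at most $C\delta/c$, and $\delta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{example}]
Let $(r,q,p)=(t^3,t^3+1,3t^3+t+3)$. These integers are pairwise coprime when $t$ is prime to $3$. Since $r/p\to1/3$ and $\kappa\to1/2$, condition \eqref{range} holds with $\delta=1/4$ for large $t$. Furthermore,
\begin{align*}
(q,p)&\equiv(1,\,t+3)\pmod r,\\
(r,p)&\equiv(-1,\,t)\pmod q,\\
(3r,3q)&\equiv(-t-3,\,-t)\pmod p.
\end{align*}
The value of a fixed nonzero quadratic form at any pair on the right is a nonzero polynomial in $t$ of degree at most two. For large $t$ it is nonzero and smaller than $t^3$ in absolute value. So the triple is $N$-generic for any given $N$ once $t$ is large, and Theorem \ref{main} applies.
\end{proof}

\begin{thebibliography}{CFG92}

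\bibitem[BKN89]{BKN} S.~Bando, A.~Kasue, and H.~Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. \textbf{97} (1989), 313--349.

\bibitem[BV83]{BV} N.~Berline and M.~Vergne, \emph{Z\'eros d'un champ de vecteurs et classes caract\'eristiques \'equivariantes}, Duke Math. J. \textbf{50} (1983), 539--549.

\bibitem[Bor93]{Borzellino} J.~Borzellino, \emph{Orbifolds of maximal diameter}, Indiana Univ. Math. J. \textbf{42} (1993), 37--53.

\bibitem[Bot67]{Bott} R.~Bott, \emph{Vector fields and characteristic numbers}, Michigan Math. J. \textbf{14} (1967), 231--244.

\bibitem[BL26]{BL} K.~Broder and R.~A. Lafuente, \emph{$T^2$-invariant Einstein metrics on closed $4$-manifolds}, arXiv:2610.18219.

\bibitem[Bry01]{Bryant} R.~Bryant, \emph{Bochner-K\"ahler metrics}, J. Amer. Math. Soc. \textbf{14} (2001), 623--715.

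\bibitem[CFG92]{CFG} J.~Cheeger, K.~Fukaya, and M.~Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. \textbf{5} (1992), 327--372.

\bibitem[CG71]{CG} J.~Cheeger and D.~Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. \textbf{6} (1971), 119--128.

\bibitem[CT06]{CT} J.~Cheeger and G.~Tian, \emph{Curvature and injectivity radius estimates for Einstein 4-manifolds}, J. Amer. Math. Soc. \textbf{19} (2006), 487--525.

\bibitem[CD26]{ChenDong} X.~Chen and C.~Dong, \emph{Einstein metrics with torus symmetry on $S^4$ and $\RR^4$}, arXiv:2610.12210.

\bibitem[DG06]{DG} L.~David and P.~Gauduchon, \emph{The Bochner-flat geometry of weighted projective spaces}, CRM Proc. Lecture Notes, vol.~40, Amer. Math. Soc., 2006, pp.~109--156.

\bibitem[Der83]{Derdzinski} A.~Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. \textbf{49} (1983), 405--433.

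\bibitem[Din11]{Ding} Y.~Ding, \emph{A restriction for singularities on collapsing orbifolds}, arXiv:1101.4444.

\bibitem[FP15]{FP} J.~Fine and D.~Panov, \emph{Circle-invariant fat bundles and symplectic Fano 6-manifolds}, J. London Math. Soc. \textbf{91} (2015), 709--730.

\bibitem[Fuk87]{Fukaya87} K.~Fukaya, \emph{Collapsing of Riemannian manifolds and eigenvalues of Laplace operator}, Invent. Math. \textbf{87} (1987), 517--547.

\bibitem[Fuk88]{Fukaya88} K.~Fukaya, \emph{A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters}, J. Differential Geom. \textbf{28} (1988), 1--21.

\bibitem[LS26]{LiSun} M.~Li and S.~Sun, \emph{Compact toric Einstein four-manifolds}, arXiv:2610.10425.

\bibitem[Lot07]{Lott07} J.~Lott, \emph{On the long-time behavior of type-III Ricci flow solutions}, Math. Ann. \textbf{339} (2007), 627--666.

\bibitem[Lot20]{Lott20} J.~Lott, \emph{The collapsing geometry of almost Ricci-flat 4-manifolds}, Comment. Math. Helv. \textbf{95} (2020), 79--98.

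\bibitem[NT08]{NT} A.~Naber and G.~Tian, \emph{Geometric structures of collapsing Riemannian manifolds I}, arXiv:0804.2275.

\bibitem[SC92]{SC} L.~Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. \textbf{36} (1992), 417--450.

\bibitem[Via12]{Viaclovsky} J.~A. Viaclovsky, \emph{Einstein metrics and Yamabe invariants of weighted projective spaces}, arXiv:1206.1285.

\bibitem[Yau76]{Yau} S.-T. Yau, \emph{Some function-theoretic properties of complete Riemannian manifold and their applications to geometry}, Indiana Univ. Math. J. \textbf{25} (1976), 659--670.

\end{thebibliography}
\end{document}
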